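\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{The}{Theorem}[subsection]
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Cor}[The]{Corollary}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Zb}{\overline{\mathbb{Z}}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\sg}{\mathfrak{s}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\el}{\mathfrak{l}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title{Congruences between automorphic forms with prescribed inertial classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

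\begin{document}

\begin{abstract}
Let $G$ be a reductive group over a totally real field which is compact at infinity and satisfies weak approximation. Fix a weight, and an inertial class at each of finitely many places. We show that the Hecke algebra of the corresponding automorphic forms has connected spectrum over $\Zb$ at all but finitely many principal levels. Hence any two such forms are joined by a chain of congruences which keeps the inertial classes. For adjoint groups we also show that the denominators of a non-trivial spectral projector are unbounded. As an application, automorphic Galois representations of unitary type, of any dimension, can be joined by congruences that all satisfy the Taylor--Wiles irreducibility condition, provided the two ends satisfy it at one suitable prime each.
\end{abstract}

\maketitle

\section{Main results}

This paper is about joining automorphic representations by congruences without giving up conditions imposed at finitely many places. The statements come first. The problem they answer and the earlier work are discussed after them.

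Let $F$ be a totally real field, with ring of finite ad\`eles $\A_f$, and let $G$ be a connected reductive group over $F$. We assume throughout that:
\begin{itemize}
\item $G_\infty:=G(F\otimes_\Q\R)$ is compact;
\item $G$ satisfies weak approximation.
\end{itemize}
The second condition holds for simply connected groups, adjoint groups, unitary groups and special orthogonal groups \cite[Ch.~7]{PR}.

Fix a finite set $\Sigma$ of finite places and write $G(\A_f)=G_\Sigma\times G^\Sigma$. Fix an inertial class (a Bernstein component) $\sg$ of $G_\Sigma$. For an irreducible representation $V$ of $G_\infty$, let $\Pi(V,\sg)$ be the set of isomorphism classes of automorphic representations $\pi$ of $G$ with $\pi_\infty\simeq V^\vee$ and $\pi_\Sigma\in\sg$. For a compact open subgroup $U\subset G^\Sigma$, let $\Pi(V,\sg,U)$ be the finite subset of those $\pi$ with $\pi^U\neq 0$. We also fix a compact open subgroup $U(1)\subset G^\Sigma$ and denote by $U(\nn)$ its principal congruence subgroups, see \ref{ss:small}.

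Let $\el$ be a maximal ideal of the ring $\Zb\subset\C$ of algebraic integers. We say that $\pi$ and $\pi'$ are \emph{congruent modulo $\el$} if their spherical Hecke eigenvalues agree modulo $\el$ at almost all places. A \emph{chain} is a finite sequence $\pi_0,\dots,\pi_k$ in which $\pi_{i-1}$ and $\pi_i$ are congruent modulo some $\el_i$. In \ref{ss:summand} we define a commutative $\Zb$-algebra $\T(V,\sg,U)$ whose characters are indexed by $\Pi(V,\sg,U)$. It contains the spherical Hecke operators, suitably scaled.

\begin{The}[see \ref{ss:proof}]\label{main}
There is a constant $c$ with the following property. If $\nn\subset\OO_F$ is an ideal prime to $\Sigma$ of norm greater than $c$, and $U$ is an open subgroup of $U(\nn)$, then $\T(V,\sg,U)$ has no idempotent other than $0$ and $1$. In particular, any two members of $\Pi(V,\sg,U)$ are joined by a chain inside $\Pi(V,\sg,U)$.
\end{The}

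One may take for $\nn$ a single large prime, or a high power of any given prime outside $\Sigma$. Nothing is assumed about $\sg$ or about the residue characteristics in $\Sigma$, and the theory of types is not used. The weight can also be allowed to vary.

\begin{Cor}[see \ref{ss:weight}]\label{allweights}
Let $\pi,\pi'$ be automorphic representations of $G$, of arbitrary weights and levels, with $\pi_\Sigma,\pi'_\Sigma\in\sg$. Then $\pi$ and $\pi'$ are joined by a chain all of whose members have their $\Sigma$-component in $\sg$.
\end{Cor}

The prototype of these statements is Mazur's theorem that the Hecke algebra of weight $2$ and prime level has connected spectrum \cite[II.10.6]{Ma}. That theorem says nothing about the forms met along a chain. This matters because automorphy lifting theorems only apply to congruences with large residual image. The usual way to secure large image is to impose a supercuspidal condition at an auxiliary place, as Khare and Wintenberger did \cite{KW}, and Dieulefait used chains of this kind to prove base change for $\GL_2$ over $\Q$ \cite{Di}.

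Dieulefait and Pacetti \cite{DP} conjectured that two-dimensional residual representations of a totally real field are always joined by \emph{safe} chains, along which lifting theorems apply. They proved a weak form of the modular case from the connectedness of Hecke algebras. This raises the problem of whether connectedness survives when local conditions are imposed. Theorem \ref{main} solves it for inertial conditions, on groups of any rank. We know of no published result of this kind in higher rank.

Here is the idea of the proof. The forms with $\Sigma$-component in $\sg$ make up a Euclidean lattice, and an idempotent of $\T(V,\sg,U)$ splits this lattice orthogonally. We adapt the argument by which Eichler \cite{Ei} and Kneser \cite{Kn} proved the uniqueness of orthogonal decompositions. It shows that the idempotent moves supports only in the direction of $G_\Sigma$, and by a distance that does not depend on the level. At small level, commutation with Hecke operators then forces it to come from the Bernstein centre of $G_\Sigma$.

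For adjoint groups the conclusion persists if bounded denominators are allowed.

\begin{The}[see \ref{ss:denominators}]\label{denominators}
Suppose that $G$ is adjoint, and write $\Pi(V,\sg)=\Pi_1\sqcup\Pi_2$ with both parts non-empty. Let $e_U\in\T(V,\sg,U)\otimes\Q$ be the idempotent that selects $\Pi_1$. There is no integer $D\geq1$ such that $De_U\in\T(V,\sg,U)$ for all open $U\subset U(1)$.
\end{The}

In other words, the congruence modules between $\Pi_1$ and $\Pi_2$ have unbounded exponent. For example, $\Pi_1$ may be the set of functorial lifts from another group.

\subsection{An application to Galois representations}\label{ss:application}
Let $L/F$ be a CM quadratic extension and let $G$ be the unitary group of a totally definite Hermitian space of dimension $n\geq2$. In order to quote the literature we make the customary assumptions that $F\neq\Q$, and that $L/F$ is unramified and $G$ is quasi-split at all finite places.

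An automorphic representation $\pi$ of $G$ and a maximal ideal $\el$ above $\ell$ give rise to a semisimple representation $\bar r_\el(\pi):\Gal(\overline L/L)\to\GL_n(\overline{\mathbb F}_\ell)$, see \ref{ss:simple}. Call the pair $(\pi,\el)$ \emph{good} if $\bar r_\el(\pi)$ is irreducible on $\Gal(\overline L/L(\zeta_\ell))$. This is the Taylor--Wiles condition. It implies adequacy when $\ell\geq2(n+1)$ \cite{GHTT}.

\begin{The}[see \ref{ss:proofsafe}]\label{safe}
Let $(\pi,\el)$ and $(\pi',\el')$ be good pairs, of residue characteristics $\ell$ and $\ell'$. Suppose that each of $\ell,\ell'$ lies below some place of $F$ that splits in $L$. Then there is a chain $\pi=\pi_0,\dots,\pi_k=\pi'$, with $\pi_{i-1}$ congruent to $\pi_i$ modulo $\el_i$, in which every pair $(\pi_i,\el_i)$ is good.
\end{The}

To prove this we first move $\pi$ and $\pi'$ to representations that are simple supercuspidal at two auxiliary places. Such representations are good at every prime, and Corollary \ref{allweights} joins them without leaving this class.

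Theorem \ref{safe} provides, in every dimension, the residual irreducibility required of a safe chain. We have no control on the primes $\el_i$ or on the local behaviour of $\pi_i$ at $\el_i$. So we do not claim that the other hypotheses of automorphy lifting theorems hold along our chains.

\section{Algebraic modular forms}

In this section $U$ is an open subgroup of $U(1)$ and $K=K_\Sigma U$, where $K_\Sigma$ is chosen as follows.

By Bernstein's theory \cite[2.13, 3.4, 3.9]{BD}, there is a compact open subgroup $K_\Sigma\subset G_\Sigma$ such that every irreducible representation in $\sg$ has non-zero $K_\Sigma$-fixed vectors, and such that the complex Hecke algebra $\HH_\Sigma$ of $(G_\Sigma,K_\Sigma)$ has two further properties:
\begin{itemize}
\item it is finitely generated;
\item it contains a \emph{primitive} central idempotent $z$ which acts on $\sigma^{K_\Sigma}$, for $\sigma$ irreducible, by $1$ if $\sigma\in\sg$ and by $0$ otherwise.
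\end{itemize}
We view $z$ as a function on $K_\Sigma\backslash G_\Sigma/K_\Sigma$. Its values are algebraic, because a commutative $\Qb$-algebra acquires no new idempotents over $\C$.

\subsection{Forms and lattices}\label{ss:forms}
The representation $V$ comes from an algebraic representation $\rho$ of $\mathrm{Res}_{F/\Q}G$. Choose a number field $E_0\subset\C$ over which $\rho$ and $z$ are defined, and write $V_{E_0}=E_0^d$. Following Gross \cite{Gr}, we put
\[
M(K)=\{f:G(\A_f)/K\to V_{\Qb}\ :\ f(\gamma g)=\rho(\gamma)f(g)\text{ for all }\gamma\in G(F)\}.
\]
The support of such an $f$ is regarded as a subset of the finite set $X_K=G(F)\backslash G(\A_f)/K$. The Hecke algebra of $(G(\A_f),K)$ acts through the operators
\[
(T_tf)(g)=\sum_{t'\in KtK/K}f(gt'),\qquad t\in G(\A_f).
\]
In particular, $h\in\HH_\Sigma$ acts by $(hf)(g)=\sum_{y\in G_\Sigma/K_\Sigma}h(y)f(gy)$. The Hecke module $M(K)\otimes\C$ is the sum, with multiplicities, of the simple modules $\pi_f^K$ for $\pi$ automorphic with $\pi_\infty\simeq V^\vee$.

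The group $G(\A_f)$ acts on the set of $\OO_{E_0}$-lattices in $V_{E_0}$. Choose a lattice $\Lambda$ fixed by $K_\Sigma U(1)$, and write $g\Lambda$ for the $\Zb$-span of its translate by $g$. We set
\[
M^\circ(K)=\{f\in M(K)\ :\ f(g)\in g\Lambda\text{ for all }g\}.
\]
If $t\in G(F_v)$ with $v\mid p$, then $p^jT_t$ preserves $M^\circ(K)$ for $j$ large. Likewise there is an integer $\nu\geq1$, independent of $U$, such that $\nu z$ preserves $M^\circ(K)$.

For each embedding $\iota:E_0\to\C$, choose a $G_\infty$-invariant Hermitian norm $\|\cdot\|_\iota$ on $V_{E_0}\otimes_\iota\C=\C^d$. If $\lambda\in V_{\Qb}$ is defined over a number field $E\supset E_0$, we put
\[
\|\lambda\|^2=\frac1{[E:\Q]}\sum_{\iota:E\to\C}\|\iota\lambda\|^2_{\iota|E_0}.
\]
This is independent of $E$ and invariant under $G(F)$. For $f\in M(K)$ we put
\[
\|f\|^2=\sum_{[g]\in X_K}\|f(g)\|^2.
\]

\begin{Lem}\label{minimum}
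There is an integer $a\geq1$ such that, for all $g\in G(\A_f)$:
\begin{enumerate}
\item every non-zero $\lambda\in g\Lambda$ satisfies $\|\lambda\|\geq a^{-2}$;
\item $g\Lambda$ contains a basis of $V_{\Qb}$ made of vectors of norm at most $a^2$.
\end{enumerate}
\end{Lem}

\begin{proof}
It is enough to let $g$ run through representatives of the finite set $X_{K_\Sigma U(1)}$. Choose $a$ such that $a\Zb^d\subset g\Lambda\subset a^{-1}\Zb^d$ for these $g$, and such that each $\|\cdot\|_\iota$ is within a factor $a$ of the standard norm. Then (2) is clear. For (1), some coordinate of $a\lambda$ is a non-zero algebraic integer. By the inequality of arithmetic and geometric means, the squared absolute values of its conjugates have mean at least $1$.
\end{proof}

\subsection{The summand attached to $\sg$}\label{ss:summand}
We put $M_\sg(K)=zM(K)$ and $M^\circ_\sg(K)=M_\sg(K)\cap M^\circ(K)$. The image of the Hecke algebra of $(G(\A_f),K)$ in $\End(M_\sg(K))$ is semisimple, with centre $\Qb^{\,\Pi(V,\sg,U)}$. We define $\T=\T(V,\sg,U)$ to be the ring of elements of this centre that preserve $M^\circ_\sg(K)$. Each $\pi\in\Pi(V,\sg,U)$ gives a character $\theta_\pi:\T\to\Zb$.

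\begin{Lem}\label{chains}
If $\T$ has no idempotent other than $0$ and $1$, then any two members of $\Pi(V,\sg,U)$ are joined by a chain inside $\Pi(V,\sg,U)$.
\end{Lem}

\begin{proof}
Choose a number field $E\supset E_0$ over which all idempotents of the above centre are defined. The elements of $\T$ defined over $E$ form an $\OO_E$-order $\T_E$ in $E^{\Pi(V,\sg,U)}$. Its spectrum is connected and is the union of the closed subsets $V(\ker\theta_\pi)$. Two of these meet only if $\theta_\pi\equiv\theta_{\pi'}$ on $\T_E$ modulo some maximal ideal $\el$. At almost every place $v\mid p$, each spherical Hecke operator lies in $\T_E[1/p]$. Hence $\pi$ and $\pi'$ are then congruent modulo $\el$.
\end{proof}

We say that a compact open subgroup $K$ of $G(\A_f)$ is \emph{free} if $G(F)$ acts freely on $G(\A_f)/K$. In that case $M(K)$ is a direct sum of copies of $V_{\Qb}$ indexed by $X_K$.

Suppose that $K$ is free. For each embedding $\iota:\Qb\to\C$, summation over $X_K$ makes $M(K)\otimes_\iota\C$ a Hilbert space. Its inner product is proportional to the $L^2$ inner product, for which right translations are unitary. This has two consequences. First,
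\begin{equation}\label{eq:normz}
\|zf\|\leq\beta\|f\|,\qquad\text{where }\beta=\max_\iota\sum_{y\in G_\Sigma/K_\Sigma}|\iota z(y)|.
\end{equation}
Second, $T_{t^{-1}}$ is the adjoint of $T_t$. So the image of the Hecke algebra is stable under adjoints, and its central idempotents are self-adjoint. If $e$ is an idempotent of $\T\otimes\Q$, then $ez$ is one of these. Averaging over $\iota$ gives
\begin{equation}\label{eq:pyth}
\|f\|^2=\|ef\|^2+\|f-ef\|^2\qquad\text{for }f\in M_\sg(K).
\end{equation}

\subsection{Small levels}\label{ss:small}
Fix a faithful representation of $G$ on $F^m$ and an $\OO_F$-lattice $P\subset F^m$ which is stable under $U(1)$. For $\nn$ prime to $\Sigma$, we let $U(\nn)$ be the kernel of the action of $U(1)$ on $P/\nn P$.

\begin{Lem}\label{separation}
Let $B\subset G_\Sigma$ and $\Theta\subset G^\Sigma$ be compact sets containing $1$, with $BK_\Sigma=B$. There is a constant $c$ such that the following holds whenever $\nn$ has norm greater than $c$ and $U\subset U(\nn)$. The group $K=K_\Sigma U$ is free, and for all $g\in G(\A_f)$ and $t\in\Theta$ the values
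\[
f(gyt'),\qquad y\in B/K_\Sigma,\quad t'\in UtU/U,
\]
of a form $f\in M(K)$ can be prescribed arbitrarily.
\end{Lem}

\begin{proof}
It suffices to show that an element $\gamma\in G(F)$ which takes one of the cosets $gyt'K$ to another, or to itself, is trivial. Such an element satisfies
\[
g^{-1}\gamma g\in BB^{-1}\times UtUt^{-1}U.
\]
Choose an integer $b\geq1$ such that $b$ times any element of $BB^{-1}$, $\Theta$ or $\Theta^{-1}$ preserves the profinite completion $\widehat P$. Then $b^2(g^{-1}\gamma g-1)\in\nn\End(\widehat P)$. Taking traces gives $b^2(\tr\gamma-m)\in\nn$.

Since $G_\infty$ is compact, $\gamma$ is diagonalizable with eigenvalues of absolute value $1$ at every real place. So all conjugates of $\tr\gamma-m$ have absolute value at most $2m$. If $\nn$ has norm greater than $c=(2mb^2)^{[F:\Q]}$, it follows that $\tr\gamma=m$, and then $\gamma=1$.
\end{proof}

\section{Idempotents}

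Fix a compact set $Z\subset G_\Sigma$ with $Z=Z^{-1}=K_\Sigma ZK_\Sigma$. We take it large enough to contain $1$, the support of $z$, and finitely many double cosets whose characteristic functions generate $\HH_\Sigma$.

The \emph{distance} from $[g]$ to $x$ in $X_K$ is the least $j\geq0$ such that $x=[gy]$ for some $y\in Z^j$. It is infinite if there is no such $j$. The support of $zf$ lies within distance $1$ of the support of $f$.

We also fix an integer $s\geq\nu^2\beta^2a^8$. It does not depend on $U$.

\subsection{Integral idempotents have bounded range}

\begin{Lem}\label{eichler}
Suppose that $K$ is free, and let $e\in\T$ be an idempotent. For every $f\in M^\circ_\sg(K)$, the support of $ef$ lies within distance $2a^4\|f\|^2$ of the support of $f$.
\end{Lem}

\begin{proof}
We may assume $f\neq0$. Choose a number field $E\supset E_0$ over which $e$ and $f$ are defined. The elements of $M^\circ_\sg(K)$ defined over $E$ form a lattice $N$ in a Euclidean space, and $eN\subset N$.

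Consider all families $(f_i)$ of non-zero elements of $N$ such that
\[
\sum_if_i=f\qquad\text{and}\qquad\sum_i\|f_i\|^2\leq\|f\|^2.
\]
There is at least one, and there are finitely many. Among those for which $\sum_i\|f_i\|^2$ is smallest, choose one with the greatest number of terms.

If $ef_i$ and $f_i-ef_i$ were both non-zero, we could replace $f_i$ by these two elements. By \eqref{eq:pyth} the sum of squared norms would not change, and the family would be longer. Hence $ef_i\in\{0,f_i\}$ for every $i$. It follows that $ef$ is supported in $Y=\bigcup_i\supp f_i$. By Lemma \ref{minimum}, this set has at most $a^4\|f\|^2$ points.

Let $Y'$ be the set of points that can be reached from $\supp f$ by steps of length at most $2$ inside $Y$. It remains to show that $Y'=Y$. Write $f_i=f_i'+f_i''$, where $f_i'$ is supported on $Y'$ and $f_i''$ on $Y\setminus Y'$. Both parts belong to $M^\circ(K)$ and are defined over $E$. From $zf_i=f_i$ we get
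\[
zf_i'-f_i'=f_i''-zf_i''.
\]
The left side is supported within distance $1$ of $Y'$, and the right side within distance $1$ of $Y\setminus Y'$. Since $Y'$ and $Y\setminus Y'$ are at distance at least $3$, both sides vanish. So $f_i'\in N$. Moreover $\sum_if_i'=f$, because $\supp f\subset Y'$. Minimality of $\sum_i\|f_i\|^2$ now forces $f_i''=0$ for all $i$.
\end{proof}

\begin{Pro}\label{range}
Suppose that $K$ is free, and let $e\in\T$ be an idempotent. Put $C=Z^{2s+1}$. Then, for $f\in M(K)$ and $g\in G(\A_f)$, the value $(ezf)(g)$ depends only on the values $f(gy)$ with $y\in C$.
\end{Pro}

\begin{proof}
By Lemma \ref{minimum}, the forms supported at a given point $x\in X_K$ have a basis made of elements $f_0\in M^\circ(K)$ with $\|f_0\|\leq a^2$. The form $\nu zf_0$ belongs to $M^\circ_\sg(K)$ and is supported within distance $1$ of $x$. By \eqref{eq:normz}, its norm is at most $\nu\beta a^2$. Lemma \ref{eichler} shows that $ezf_0$ is supported within distance $2s+1$ of $x$, which is the assertion.
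\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{ss:proof}
We begin by choosing the constant. Let $K'_\Sigma\subset K_\Sigma$ be an open subgroup which acts trivially on the finite set $C/K_\Sigma$. We claim that there is a finite set $\Theta_0\subset G^\Sigma$ such that the group $\Delta$ generated by $\Theta_0$ and $U(1)$ satisfies:
\begin{itemize}
\item[(i)] $G(\A_f)=G(F)K'_\Sigma\Delta$;
\item[(ii)] $\rho(G(F)\cap K'_\Sigma\Delta)$ spans $\End(V)$.
\end{itemize}Indeed, by weak approximation each of the finitely many points of $X_{K'_\Sigma U(1)}$ has a representative in $G^\Sigma$. Putting these in $\Theta_0$ gives (i). By weak approximation again, $G(F)\cap K'_\Sigma G^\Sigma$ is dense in $G_\infty$. As $V$ is irreducible, finitely many elements of this group span $\End(V)$. Adding their components in $G^\Sigma$ to $\Theta_0$ gives (ii).

Let $c$ be the constant of Lemma \ref{separation} for $B=C^2$ and $\Theta=\Theta_0\cup U(1)$. Take $\nn$ and $U$ as in the theorem, so that $K$ is free. Let $e\in\T$ be an idempotent and put $A=ez$. This endomorphism of $M(K)$ commutes with all Hecke operators.

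\begin{Pro}\label{local}
The operator $A$ is the action of an element $h\in\HH_\Sigma$ supported in $C$.
\end{Pro}

\begin{proof}
By Proposition \ref{range}, and Lemma \ref{separation} with $t=1$, there are unique endomorphisms $h(g,y)$ of $V_{\Qb}$ such that
\[
(Af)(g)=\sum_{y\in C/K_\Sigma}h(g,y)f(gy)\qquad\text{for all }f\in M(K).
\]
Uniqueness gives, for $\gamma\in G(F)$, $k\in K_\Sigma$ and $u\in U$,
\begin{equation}\label{eq:equiv}
h(\gamma gku,y)=\rho(\gamma)\,h(g,ky)\,\rho(\gamma)^{-1}.
\end{equation}
Let $t\in\Theta$. The identity $(AT_tf)(g)=(T_tAf)(g)$ reads
\[
\sum_{y,t'}h(g,y)f(gyt')=\sum_{y,t'}h(gt',y)f(gyt'),
\]
where $y\in C/K_\Sigma$ and $t'\in UtU/U$. By Lemma \ref{separation} the values $f(gyt')$ are arbitrary. Therefore $h(gt,y)=h(g,y)$ for all $g$ and $y$.

Thus $g\mapsto h(g,y)$ is right invariant under $\Delta$. By \eqref{eq:equiv} it is also right invariant under $K'_\Sigma$. It follows from \eqref{eq:equiv} and (ii) that $h(1,y)$ is a scalar, say $h(y)$. It then follows from (i) that $h(g,y)=h(y)$ for all $g$. Finally \eqref{eq:equiv} gives $h(ky)=h(y)$ for $k\in K_\Sigma$, so that $h\in\HH_\Sigma$.
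\end{proof}

Let $\xi$ run through the generators of $\HH_\Sigma$ supported in $Z$. The elements
\[
h^2-h,\qquad hz-h,\qquad h\xi-\xi h
\]
of $\HH_\Sigma$ annihilate $M(K)$ and are supported in $C^2$. By Lemma \ref{separation} with $t=1$, they are zero. So $h$ is a central idempotent of $\HH_\Sigma$ with $hz=h$. Since $z$ is primitive, $h$ is $0$ or $z$, and therefore $e$ is $0$ or $1$. The statement about chains follows from Lemma \ref{chains}. \qed

\subsection{Changing the weight}\label{ss:weight}
We will use the lifting lemma of Deligne and Serre \cite[6.11]{DS}. It concerns commuting endomorphisms of a finite free module over a discrete valuation ring. It says that any system of eigenvalues which occurs in the reduction of the module lifts to a system which occurs in the module, after a finite extension of the ring.

\begin{proof}[Proof of Corollary \ref{allweights}]
Let $\pi\in\Pi(V,\sg)$ and $\pi'\in\Pi(V',\sg)$, and choose lattices $\Lambda,\Lambda'$ as in \ref{ss:forms}. Let $\ell$ be a prime which lies below no place of $\Sigma$ and at which the values of $z$ are integral. Choose $\el$ above $\ell$. Take $U$ so small that:
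\begin{itemize}
\item $\pi$ and $\pi'$ have non-zero $U$-fixed vectors;
\item $K$ is free and acts trivially on $\Lambda/\ell\Lambda$ and $\Lambda'/\ell\Lambda'$;
\item Theorem \ref{main} applies to $(V',\sg,U)$.
\end{itemize}
Send $f\in M^\circ(K)$ to the function $g\mapsto\rho(g_\ell)^{-1}f(g)\bmod\el$, where $g_\ell$ is the component of $g$ above $\ell$. This identifies $M^\circ(K)/\el$ with $\Phi\otimes\Lambda/\el\Lambda$, where $\Phi$ is the space of $\Zb/\el$-valued functions on $X_K$. The identification commutes with the Hecke operators away from $\ell$, and in particular with $z$.

As $z$ is integral at $\el$, the reduction of $M^\circ_\sg(K)$ is a sum of copies of $z\Phi$. The same holds in weight $V'$. So the eigenvalues of $\pi$ modulo $\el$ occur in the reduction of the lattice of weight $V'$. By the lifting lemma, $\pi$ is congruent to some $\pi''\in\Pi(V',\sg,U)$. Theorem \ref{main} joins $\pi''$ to $\pi'$.
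\end{proof}

\subsection{Proof of Theorem \ref{denominators}}\label{ss:denominators}
Let $M$ be the union of the spaces $M(K_\Sigma U)$. The group $G^\Sigma$ acts on $M$ by right translation. The operators $e_Uz$ fit together into an endomorphism $A$ of $M$ which commutes with $G^\Sigma$ and with $\HH_\Sigma$.

Put $X=G(F)\backslash G(\A_f)/K_\Sigma$. Since $G(F)$ is discrete in $G(\A_f)$, distinct points of $X$ have distinct images in $X_{K_\Sigma U}$ for $U$ small. Hence the values of an element of $M$ at finitely many distinct points of $X$ can be prescribed arbitrarily. As $G_\Sigma/K_\Sigma$ embeds in $X$, the algebra $\HH_\Sigma$ acts faithfully on $M\otimes\C$.

Suppose now that an integer $D$ as in the theorem exists.

\begin{Lem}\label{atoms}
There are $g_1,\dots,g_k\in G(\A_f)$, distinct in $X$, and non-zero endomorphisms $h_i$ of $V_{\Qb}$, such that $(Af)(1)=\sum_ih_if(g_i)$ for all $f\in M$.
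\end{Lem}

\begin{proof}
We only consider those $U$ for which $K=K_\Sigma U$ is free, and view $A$ on $M(K)$ as a matrix of blocks indexed by $X_K\times X_K$. Let $f_0$ be as in the proof of Proposition \ref{range}. Then $D\nu Af_0$ lies in $M^\circ(K)$, and its norm is at most $D\nu\beta a^2$ by \eqref{eq:normz} and \eqref{eq:pyth}. By Lemma \ref{minimum}, its support has at most $D^2s$ points. So each column of the matrix has at most $dD^2s$ non-zero blocks. Since $A$ is self-adjoint, so does each row.

Let $Y_U\subset X_K$ be the support of the row of $[1]$. For $U'\subset U$, the image of $Y_{U'}$ contains $Y_U$. Choose $U_1$ with $|Y_{U_1}|$ maximal. Then $Y_{U'}$ maps bijectively onto $Y_U$ whenever $U'\subset U\subset U_1$. By compactness of $U_1$, there are $g_1,\dots,g_k$ which represent $Y_U$ for all $U\subset U_1$. At each such level $(Af)(1)$ has the required form. The coefficients $h_i$ are already determined by the forms of level $U_1$, so they do not depend on $U$.
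\end{proof}

Let $\Gamma$ be the group of $\gamma\in G(F)$ with $\gamma_\Sigma\in K_\Sigma$. It is dense in $G_\infty\times K_\Sigma$. For $\gamma\in\Gamma$ we have $(Af)(\gamma^\Sigma)=\rho(\gamma)(Af)(1)$, that is,
\begin{equation}\label{eq:gamma}
\sum_ih_if(g_i\gamma^\Sigma)=\rho(\gamma)\sum_ih_if(g_i)\qquad\text{for all }f\in M.
\end{equation}
The next step is the classical argument that determines the commensurator of an arithmetic group, compare \cite{Bo}.

\begin{Lem}
Each $g_i$ belongs to $G(F)G_\Sigma$.
\end{Lem}

\begin{proof}
By \eqref{eq:gamma}, right multiplication by $\gamma^\Sigma$ permutes the points $[g_i]$ of $X$. So a subgroup $\Gamma'$ of finite index in $\Gamma$ fixes all of them. Fix $i$. For each $\gamma\in\Gamma'$ there is then an element $\gamma'\in G(F)$ such that
\[
g_{i,v}\,\gamma\,g_{i,v}^{-1}=\gamma'\qquad\text{for every finite }v\notin\Sigma.
\]
The compact group $G_\infty$ is connected, so $\Gamma'$ is dense in it and is Zariski dense in $G$. The Zariski closure of the set of pairs $(\gamma,\gamma')$ is defined over $F$, and over $F_v$ it becomes the graph of conjugation by $g_{i,v}$. Hence it is the graph of an inner automorphism defined over $F$. As $G$ is adjoint, this automorphism is conjugation by some $\delta\in G(F)$, and $g_{i,v}=\delta$ for every finite $v\notin\Sigma$.
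\end{proof}

We can therefore write $(Af)(1)=\sum_yh(y)f(y)$ for a finitely supported function $h:G_\Sigma/K_\Sigma\to\End(V_{\Qb})$. Equation \eqref{eq:gamma} becomes
\[
h(\gamma_\Sigma y)=\rho(\gamma)h(y)\rho(\gamma)^{-1}\qquad\text{for }\gamma\in\Gamma.
\]
By density of $\Gamma$ in $G_\infty\times K_\Sigma$, the function $h$ is scalar valued and left $K_\Sigma$-invariant. So $h\in\HH_\Sigma$.

The forms $Af$ and $hf$ agree on $G^\Sigma$, because both operators commute with $G^\Sigma$. Hence they agree on $G(F)G^\Sigma K_\Sigma=G(\A_f)$. By faithfulness, $h$ is a central idempotent of $\HH_\Sigma$ with $hz=h$. Thus $A$ is $0$ or $z$, and one of $\Pi_1,\Pi_2$ is empty. This contradiction proves the theorem. \qed

\section{Unitary groups}

\subsection{Enlarging the level group}
The following lemma holds for any $G$ as above. Its use to produce congruences with supercuspidal forms is due to Scholze \cite{Sch} and to Fintzen and Shin \cite{FS}. If $\chi$ is a smooth character of a compact open subgroup $J\subset G(\A_f)$, we say that $\pi$ \emph{contains} $\chi$ if $J$ acts through $\chi$ on some non-zero vector of $\pi_f$.

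\begin{Lem}\label{enlarge}
Suppose that $J$ is free, and that $J'\subset J$ is an open normal subgroup whose index is a power of the prime $\ell$. If $\pi$ contains $\chi|_{J'}$, then for every $\el$ above $\ell$ there is an automorphic representation which contains $\chi$ and is congruent to $\pi$ modulo $\el$.
\end{Lem}

\begin{proof}
Let $\pi_\infty\simeq V^\vee$, and choose a lattice $\Lambda$ fixed by $J$. Let $M^\circ(J,\chi)$ be the module of functions $f$ on $G(\A_f)$ with
\[
f(g)\in g\Lambda,\qquad f(\gamma gk)=\chi(k)\rho(\gamma)f(g)\qquad(\gamma\in G(F),\ k\in J).
\]
Define $\overline M(J,\chi)$ in the same way, with $g\Lambda/\el g\Lambda$ in place of $g\Lambda$. Since $J$ is free, $\overline M(J,\chi)$ is the reduction of $M^\circ(J,\chi)$. The same holds for $J'$.

The $\ell$-group $J/J'$ acts on $\overline M(J',\chi)$ by $(kf)(g)=\chi(k)^{-1}f(gk)$, and its space of fixed vectors is $\overline M(J,\chi)$. This action commutes with the spherical Hecke operators at almost all places. The eigenspace of these operators attached to $\pi$ modulo $\el$ is non-zero, so it contains a non-zero fixed vector. We conclude by the lifting lemma recalled in \ref{ss:weight}.
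\end{proof}

\subsection{Simple supercuspidal components}\label{ss:simple}
From now on $G$ is as in \ref{ss:application}. If a place $v$ of $F$ splits in $L$, we choose a place of $L$ above it and identify $G(F_v)$ with $\GL_n(F_v)$ accordingly.

Let $\pi$ be an automorphic representation of $G$, and let $\el$ lie above $\ell$. By \cite{La} and \cite[Thm.~2.3]{Gu}, there is a semisimple $n$-dimensional $\ell$-adic representation $r_\el(\pi)$ of $\Gal(\overline L/L)$ with the following property. At each split place $v\nmid\ell$, its restriction to the Weil group agrees, up to semisimplification, with the Langlands parameter of $\pi_v\otimes|\det|^{(1-n)/2}$. We write $\bar r_\el(\pi)$ for its semisimplified reduction. By Chebotarev's theorem, representations that are congruent modulo $\el$ have isomorphic $\bar r_\el$.

Let $v$ be a split place, with uniformizer $\varpi$ and residue field $\mathbb F_q$ of characteristic $p$. Let $I_v\subset\GL_n(F_v)$ be the standard pro-$p$ Iwahori subgroup, and let $\mu_v$ be the group of scalar matrices of order dividing $q-1$. Fix a non-trivial additive character $\psi$ of $\mathbb F_q$. We define a character of $\mu_vI_v$ by
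\[
\chi_v(\zeta g)=\psi(g_{12}+\dots+g_{n-1,n}+\varpi^{-1}g_{n1}),\qquad\zeta\in\mu_v,\ g\in I_v.
\]
It is normalized by the matrix $\omega$ whose entries are $1$ just above the diagonal, $\varpi$ in position $(n,1)$, and $0$ elsewhere.

By \cite{KL} (see also \cite[\S9]{GR}), every extension of $\chi_v|_{I_v}$ to $\langle\omega\rangle\mu_vI_v$ induces compactly to an irreducible supercuspidal representation of conductor $n+1$. By Frobenius reciprocity, these are the only irreducible representations that contain $\chi_v|_{I_v}$. Since $\det\omega$ is a uniformizer, those that contain $\chi_v$ itself are unramified twists of one another. They form a single inertial class $\sg_v$.

\begin{Lem}\label{good}
Suppose that $\pi_v$ contains $\chi_v|_{I_v}$. Then $(\pi,\el)$ is good for every $\el$ of residue characteristic $\ell\neq p$.
\end{Lem}

\begin{proof}
The parameter of $\pi_v$ is irreducible, of dimension $n\geq2$ and Artin conductor $n+1$. So its Swan conductor is $1$ and its only break is $1/n$. Reduction modulo $\ell$ does not change the breaks, because wild inertia is a pro-$p$ group. An inertia-stable subspace of dimension $j$ in the reduction therefore has Swan conductor $j/n$. This must be an integer \cite[\S19.3]{Se}, so $j$ is $0$ or $n$.

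Thus $\bar r_\el(\pi)$ is irreducible on the inertia group at $v$. As $v\nmid\ell$, this group is contained in $\Gal(\overline L/L(\zeta_\ell))$.
\end{proof}

\subsection{Proof of Theorem \ref{safe}}\label{ss:proofsafe}
Choose split places $v_1,v_2$ whose residue characteristics $p_1,p_2$ are distinct and different from $\ell$ and $\ell'$. Put $\Sigma=\{v_1,v_2\}$ and $\sg=\sg_{v_1}\times\sg_{v_2}$. By Lemma \ref{good}, a representation with $\Sigma$-component in $\sg$ is good at every prime. By Corollary \ref{allweights}, any two such representations are joined by a chain of good congruences. So it is enough to join $\pi$ to one of them by good congruences, since the same argument will apply to $\pi'$.

Let $v_0$ be a split place above $\ell$. Consider
\[
J=I_{v_0}\times\mu_{v_1}I_{v_1}\times\mu_{v_2}I_{v_2}\times J^*,\qquad
\chi=\chi_{v_0}|_{I_{v_0}}\otimes\chi_{v_1}\otimes\chi_{v_2}\otimes1,
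\]
where $J^*$ is a compact open subgroup away from $v_0,v_1,v_2$. Choose open normal subgroups $J_i\subset I_{v_i}$ on which $\chi_{v_i}$ is trivial. If $J^*$ and the $J_i$ are small enough, then $J$ is free by Lemma \ref{separation}, and $\pi$ has a non-zero vector fixed by $J_0\times J_1\times J_2\times J^*$. So $\pi$ contains the restriction of $\chi$ to this subgroup.

We pass from this subgroup to $J$ one prime at a time, much as is done for Lusztig series in \cite[\S2.2]{DL}:
\begin{enumerate}
\item replace $J_0$ by $I_{v_0}$;
\item replace $J_1$ by $I_{v_1}$, and then $J_2$ by $I_{v_2}$;
\item adjoin the Sylow subgroups of $\mu_{v_1}\times\mu_{v_2}$, one after another.
\end{enumerate}
Each group in this sequence is normal of prime power index in the next. Applying Lemma \ref{enlarge} at each step gives a chain from $\pi$ to a representation that contains $\chi$, and hence has its $\Sigma$-component in $\sg$.

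In step (1) we work modulo the given ideal $\el$, so that congruence is good by hypothesis. The congruences in step (2) have residue characteristic $p_1$ or $p_2$, and they are good by Lemma \ref{good} at $v_0$. Those in step (3) are good by Lemma \ref{good} at $v_1$ or $v_2$. \qed

\end{document}
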